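\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\VV}{\mathbf{V}}

\begin{document}

\title[Equidistribution along closed geodesics]{Equidistribution of Hecke--Maass forms along closed geodesics on the modular surface}
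\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ell$ be a closed geodesic on $\SL_2(\Z)\backslash\mathbb{H}$. We prove that the mass of a Hecke--Maass cusp form equidistributes along $\ell$, and give an asymptotic formula for its $L^2$-restriction norm. The result is unconditional for all but $O(\exp((\log X)^{2/3+\varepsilon}))$ of the roughly $X^2/12$ forms with spectral parameter at most $X$. It holds for every form, with a power saving, if certain L-functions have a zero-free strip of any fixed width. Neither the Ramanujan conjecture nor the Lindel\"of hypothesis is used. The main new step is an amplification argument which exploits oscillation in the Hecke returns to a thin tube around $\ell$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent We study the size and the distribution of a Laplace eigenfunction along a closed geodesic. On a compact surface, an $L^2$-normalized eigenfunction of frequency $t\geq 1$ has norm $O(t^{1/4})$ on a geodesic segment \cite{BGT,Rez}. For Hecke eigenfunctions on compact arithmetic surfaces, Marshall \cite{Mar} lowered the exponent to $3/14+\varepsilon$; see also \cite{HH}.

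Throughout, $f$ is a real-valued Hecke--Maass cusp form for $\SL_2(\Z)$ with $\|f\|_2=1$ for the measure $y^{-2}dx\,dy$. It has Laplace eigenvalue $1/4+t^2$, Hecke eigenvalues $\lambda_f(n)$ and parity $\epsilon_f=\pm1$. Let $\mathcal{C}_D$ be the union of the closed geodesics of fundamental discriminant $D>1$, one for each narrow ideal class. Taking up a proposal of Sarnak \cite{Sar}, Abou Ali \cite{AA} obtained the following.

\begin{theorem*}
If $\theta$ is an admissible exponent towards the Ramanujan conjecture, such as $\theta=7/64$, then $\|f|_{\mathcal{C}_D}\|_2\ll_{D,\varepsilon}t^{\theta+\varepsilon}$.
\end{theorem*}

\noindent Much more than the bound $t^\varepsilon$ should be true: the measure $|f|^2ds$ should equidistribute along the geodesic. On the imaginary axis, where the bound $t^\varepsilon$ is known \cite{GRS}, this is a conjecture of Young \cite{You1}, who proved its analogue for Eisenstein series \cite{You1,You2}. Sun and Zhang treat that geodesic for a density one set of cusp forms \cite{SZ1}, and under the Lindel\"of hypothesis \cite{SZ2}. For closed geodesics, Humphries \cite{Hum} has announced equidistribution under the generalized Lindel\"of hypothesis. There are also general density one theorems for curves satisfying an asymmetry condition \cite{DZ,TZ}.

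We prove equidistribution on closed geodesics unconditionally, outside a very small set of forms. Let $\ell$ be a single closed geodesic, of discriminant $D$ (not necessarily fundamental) and length $|\ell|$. We identify it with $\R/|\ell|\Z$ by arc length. Put $N=D$ if $D$ is odd and $N=D/4$ otherwise, and define
\begin{equation}\label{eq:kappa}
\kappa_f(N)\coloneqq\frac{\epsilon_f}{\sqrt N\prod_{p\mid N}(1+1/p)}\sum_{d^2\mid N}\frac{\mu(d)}{d}\lambda_f\Big(\frac N{d^2}\Big).
\end{equation}

\begin{theoremA}
There is an absolute constant $c>0$ with the following property. Let $\ell$ be a closed geodesic, $\varepsilon>0$, $X\geq3$ and $(\log X)^{-1/3+\varepsilon}\leq\eta\leq1$. Then all but $O_{\ell,\varepsilon}(X^\eta)$ of the forms $f$ with $X\leq t\leq2X$ satisfy
\[
\int_\ell\psi|f|^2\,ds=\frac3\pi\big(1+\kappa_f(N)\big)\int_\ell\psi\,ds+O_{\ell,\varepsilon}\big(\|\psi\|_{C^1}\,t^{-c\eta^3}\big)
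\]
for every $\psi\in C^1(\ell)$.
\end{theoremA}

\noindent The term $\kappa_f(N)$ appears because the reflection in $\ell$ is given by an integral matrix of determinant $-N$. Young \cite{You2} found a similar term on rational vertical geodesics. For fixed $\eta$, Theorem A saves a power of $t$. Taking $\eta=(\log X)^{-1/3+\varepsilon/2}$ in each dyadic range gives the following.

\begin{corollary*}
Let $D>1$ be a fundamental discriminant and $0<\varepsilon<1/3$. Outside a set containing $O_{D,\varepsilon}(\exp((\log X)^{2/3+\varepsilon}))$ forms with $t\leq X$, we have
\[
\|f|_{\mathcal{C}_D}\|_2^2=\frac3\pi|\mathcal{C}_D|\Big(1+\epsilon_f\prod_{p\mid N}\frac{\lambda_f(p)}{p^{1/2}+p^{-1/2}}\Big)+O_{D,\varepsilon}\big(e^{-(\log t)^\varepsilon}\big).
\]
In particular, by the Kim--Sarnak bound, $\|f|_{\mathcal{C}_D}\|_2\asymp_D1$ for these forms once $t$ is large.
\end{corollary*}

\noindent The exceptional forms can be described by zeros of L-functions. We write $C(\sigma)$ for the analytic conductor of $\sigma$.

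\begin{definition*}
We call $f$ \emph{$\rho$-regular} if
\[
L(s,\Ad f\times\sigma)\neq0\qquad\text{for }\Re s\geq1-\rho,\quad|\Im s|\leq t^\rho+6,
\]
whenever $\sigma$ has conductor dividing $N$ and is either a primitive Dirichlet character (possibly trivial) or a cuspidal representation of $\PGL_2(\A)$ with $C(\sigma)\leq t^\rho$.
\end{definition*}

\begin{theoremB}
Let $(\log t)^{-1/3+\varepsilon}\leq\rho\leq1/4$. Every $\rho$-regular form satisfies the asymptotic formula of Theorem A with error $O_{\ell,\varepsilon}(\|\psi\|_{C^1}t^{-c\rho^3})$, where $c>0$ is absolute.
\end{theoremB}

\noindent Thus a zero-free strip of any fixed width gives equidistribution for all forms. We do not prove that the exceptional set is empty, and we obtain no new bound for its members.

\subsection*{Sketch of proof}
We expand $f|_\ell$ in a Fourier series and sort the frequencies $r$ by the size of $T=t-|r|$. If $T$ is at most a small power of $t$, Waldspurger's formula and the subconvexity theorem of Michel and Venkatesh suffice. If $T$ is nearly as large as $t$, we obtain the main term from effective quantum unique ergodicity on $\Gamma_0(N)\backslash\PSL_2(\R)$, using test vectors in the spirit of \cite{BR,NV,Rez}. The route from zero density estimates to quantum unique ergodicity is that of \cite{BTZ,HT}.

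The difficulty lies in between. Put $\delta=(T/t)^{1/2}$. The frequencies at distance $T$ contribute $\delta^{-1}$ times the mass in a tube of radius $\delta$ around $\ell$ in the unit tangent bundle. We therefore need this mass to be smaller than $\delta$. Amplification, as in \cite{BL,IS,Mar}, gives at best $M^{-1}+M\delta^2$ with an amplifier of length $M$. The second term counts the Hecke translates which return to the tube, and no choice of $M$ beats $\delta$.

We show that most returns contribute little. They lie on lines $\gamma+\Z\cdot\mathrm{Id}$, and the matrices on one line belong to a single torus. Summing a squared matrix coefficient along the line gives an exponential sum in the spectral variable of that torus. By Vinogradov's estimate the sum is small, unless the vector correlates with an approximate eigenvector of the torus. An uncertainty principle shows that this cannot happen for many of the tori at once. We can then take $M$ larger than $1/\delta$ by a small power of $t$.

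\section{Background material and setup}

\noindent Implied constants may depend on $\ell$ and $\varepsilon$. The exponents $A,c_0,c_1,\dots$ are positive and absolute. We assume that $t$ is large and that $(\log t)^{-1/3+\varepsilon}\leq\rho\leq1/4$. In particular, $t^{c\rho^3}$ exceeds any fixed power of $\log t$ for each fixed $c>0$. We put $\hat\alpha(r)=\int\alpha(u)e^{iru}du$.

\subsection{Closed geodesics and their reflections}
Let $G=\PSL_2(\R)$ and $\Gamma=\PSL_2(\Z)$, with Haar measure such that $\Gamma\backslash G$ has volume $\pi/3$. A real matrix of positive determinant is viewed in $G$ by rescaling. Put
\[
m=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad Y_0=\frac m2,\quad Y_1=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad Y_2=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad a(s)=e^{sY_0}.
\]
Choose $g_0\in G$ so that $\ell$ is parametrized by $s\mapsto g_0a(s)i$. Then $|\ell|$ is the least $s>0$ with $g_0a(s)g_0^{-1}\in\Gamma$. Define
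\[
R\coloneqq\sqrt N\,g_0mg_0^{-1}.
\]
If $\ell$ belongs to the primitive form $[a,b,c]$, then $\pm R$ is $\left(\begin{smallmatrix}-b&-2c\\2a&b\end{smallmatrix}\right)$ for odd $D$, and half of this matrix for even $D$. So $R$ is a primitive integral matrix with $\tr R=0$ and $R^2=N$, and $N$ is not a square. The map $z\mapsto R\bar z$ is the reflection in the lift $g_0(i\R_{>0})$ of $\ell$.

For $0<\delta\leq1$ we define the tube
\begin{equation}\label{eq:tube}
\mathcal{U}_\delta\coloneqq\{e^{s_0Y_0}e^{s_1\delta Y_1}e^{s_2\delta Y_2}\mid|s_0|,|s_1|,|s_2|\leq1\}.
\end{equation}
The basis $Y_0,\delta Y_1,\delta Y_2$ has bounded structure constants. Hence the coordinate vector fields in \eqref{eq:tube} are expressed in this basis by a matrix of polynomials in $s_0,s_1,s_2$ with bounded coefficients, and this matrix has determinant $1$. Haar measure is a constant times $\delta^2ds_0ds_1ds_2$. The Sobolev inequality on the cube therefore gives
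\begin{equation}\label{eq:sobolev}
\sup_{\mathcal{U}_\delta}|F|\ll\delta^{-2}\sum_{\mathcal{D}}\int_{\mathcal{U}_\delta}|\mathcal{D}F(g)|\,dg\qquad(F\in C^\infty(G)),
\end{equation}
where $\mathcal{D}$ runs over products of at most three of $Y_0,\delta Y_1,\delta Y_2$.

\subsection{The principal series}
We realize the principal series $\pi_t$ on $L^2(\R)$ by
\[
\pi_t(g)v(x)=|cx+d|^{-1-2it}v\Big(\frac{ax+b}{cx+d}\Big),\qquad g^{-1}=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\SL_2(\R).
\]
A spherical unit vector is $v_0(x)=\pi^{-1/2}(1+x^2)^{-1/2-it}$. There is an equivariant isometry $v\mapsto\phi_v$ into $L^2(\Gamma\backslash G)$ with $\phi_{v_0}(g)=f(gi)$, and every $\phi_v$ has the Hecke eigenvalues of $f$. For a smooth vector $v$ put
\[
\mathcal{S}(v)\coloneqq\|v\|+t^{-1}\sum_j\|Y_jv\|.
\]
For $\alpha\in C_c^\infty(\R)$ let $v_\alpha(x)=x^{-1/2-it}\alpha(\log x)$ if $x>0$, and $v_\alpha(x)=0$ otherwise. Then $\|v_\alpha\|=\|\alpha\|_2$, and $a(s)$ acts by $\alpha\mapsto\alpha(\cdot-s)$. The Lie algebra acts by
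\begin{equation}\label{eq:lie}
Y_0\alpha=-\alpha',\qquad Y_1\alpha=-e^{-u}\big(\alpha'-(\tfrac12+it)\alpha\big),\qquad Y_2\alpha=e^u\big(\alpha'+(\tfrac12+it)\alpha\big).
\end{equation}

\subsection{Matrix coefficients}
We need a local form of Schur orthogonality. Here $\|g\|$ is the operator norm of a lift of $g$ to $\SL_2(\R)$.

\begin{lemma}\label{lem:schur}
Let $\tau\geq1$ and $B\geq2$. If $F\in L^2(G)$ is supported in $\|g\|\leq B$, then $\|\pi_\tau(F)\|_{\mathrm{op}}^2\ll\tau^{-1}(\log B)\|F\|_2^2$. Moreover, for all $v,w$,
\[
\int_{\|g\|\leq B}|\langle\pi_\tau(g)v,w\rangle|^2dg\ll\frac{\log B}\tau\|v\|^2\|w\|^2.
\]
\end{lemma}

\begin{proof}
Realize all the $\pi_z$ on $L^2$ of the circle and fix unit vectors $v,w$. The function $q(z)=\langle\pi_z(F)v,w\rangle$ is entire and $|q(z)|\leq\|F\|_1B^{2|\Im z|}$. The Plancherel theorem for $G$ gives $\int_\R|q(z)|^2z\tanh(\pi z)\,dz\ll\|F\|_2^2$. Put
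\[
q_1(z)=q(z)\,\frac z\tau\,\frac{\sin(z-\tau)}{z-\tau}.
\]
For real $z$ we have $|z|\leq\tau(1+|z-\tau|)$, so $|q_1(z)|^2\ll\tau^{-1}|q(z)|^2z\tanh(\pi z)$. Since $q_1$ has exponential type $O(\log B)$, the Paley--Wiener theorem and Cauchy--Schwarz give
\[
|q(\tau)|^2=|q_1(\tau)|^2\ll(\log B)\|q_1\|_{L^2(\R)}^2\ll\tau^{-1}(\log B)\|F\|_2^2.
\]
For the second claim, take $F$ to be the conjugate of the matrix coefficient, cut off to $\|g\|\leq B$.
\end{proof}

\noindent The next lemma is our uncertainty principle for two tori.

\begin{lemma}\label{lem:tori}
Let $\vv$ be a vector of norm at most $1$ in a unitary representation of $G$, and suppose that $\int_G|\langle g\vv,\vv\rangle|^2dg\ll1/t$. Let $H,H'$ be real traceless matrices with $H^2=H'^2=1$ and $\Delta\coloneqq|1-\frac14\tr(HH')^2|>0$. Then
\[
\int_{[-1,1]^3}\big|\langle e^{s_1H}e^{s_2H'}e^{s_3H}\vv,\vv\rangle\big|^2ds_1ds_2ds_3\ll(t\Delta)^{-1/2}.
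\]
\end{lemma}

\begin{proof}
Consider the map $(s_1,s_2,s_3)\mapsto g=e^{s_1H}e^{s_2H'}e^{s_3H}$. To study it we may conjugate, so that $H'=m$ and $H=\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)$ with $|bc|=\Delta$. Its Jacobian is a constant times the determinant of the three vectors $e^{-s_2H'}He^{s_2H'}$, $H'$, $H$. In the coordinates $(a,b,c)$ this determinant has absolute value $2\Delta|\sinh2s_2|$.

The map is at most two-to-one on $s_2\neq0$. Indeed, $\frac12\tr(HgHg^{-1})=a^2+bc\cosh2s_2$ determines $|s_2|$. For given $s_2\neq0$, the matrices $H$ and $e^{s_2H'}He^{-s_2H'}$ are linearly independent. Their one-parameter groups then meet trivially, so $g$ determines $s_1$ and $s_3$.

The region $|s_2|\geq\omega$ therefore contributes $O((t\Delta\omega)^{-1})$, and its complement contributes $O(\omega)$. Take $\omega=(t\Delta)^{-1/2}$.
\end{proof}

\subsection{L-functions}\label{sec:L}
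We use the Kim--Sarnak exponent $7/64$ \cite{Kim}, the bound $L(1,\Ad f)\gg1/\log t$ from the appendix to \cite{HL}, and the following results. In (i) and (ii), $\Pi$ and $\sigma$ are unitary cuspidal representations of $\mathrm{GL}_3(\A)$ and of $\mathrm{GL}_n(\A)$ with $n\leq2$.
\begin{enumerate}[(i)]
\item (Brumley--Thorner--Zaman \cite{BTZ}.) Normalize central characters to be trivial on $\R_{>0}$, and let $Q,T\geq1$. For given $\sigma$, the functions $L(s,\Pi\times\sigma)$ with $C(\Pi)\leq Q$ have in total $O((C(\sigma)QT)^{A\rho})$ zeros with $\Re s\geq1-\rho$ and $|\Im s|\leq T$. This is unconditional in these degrees.
\item (Soundararajan--Thorner \cite[Theorem 1.1 and Section 2]{ST}.) If $0\leq\rho'<1/2$ and $L(s,\Pi\times\sigma)$ has no zero with $\Re s>1-\rho'$ and $|\Im s|\leq6$, then
\[
L(1/2,\Pi\times\sigma)\ll|L(3/2,\Pi\times\sigma)|^2\big(C(\Pi)^nC(\sigma)^3\big)^{1/4-10^{-9}\rho'}.
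\]
Also, $-\frac{L'}L(1+\omega,\Pi\times\widetilde\Pi)\ll\omega^{-1}+\log(2C(\Pi))$ for $\omega>0$.
\item (Michel--Venkatesh \cite[Theorem 1.1]{MV}.) There is an absolute $\delta_0>0$ such that $L(1/2,\Pi')\ll_KC(\Pi')^{1/4-\delta_0}$ for all unitary cuspidal $\Pi'$ on $\mathrm{GL}_2$ over a number field $K$.
\end{enumerate}

\begin{lemma}\label{lem:density}
The number of forms with $X\leq t\leq2X$ which are not $\rho$-regular is $O(X^{A'\rho})$, with $A'$ absolute.
\end{lemma}

\begin{proof}
A form of level one has no nontrivial quadratic twist of level one. Hence $\Ad f$ is cuspidal and determines $f$ up to sign \cite{Ram}. Its analytic conductor is $O(X^2)$. By Weyl's law there are $O(X^{O(\rho)})$ relevant $\sigma$. Apply (i) to each of them.
\end{proof}

\noindent Let $\Sigma_N$ be the set of infinite-dimensional automorphic representations occurring in the spectral decomposition of $L^2(\Gamma_0(N)\backslash G)$. It consists of the cuspidal representations of $\PGL_2(\A)$ of conductor dividing $N$, and the Eisenstein representations $\chi|\cdot|^{i\tau}\boxplus\bar\chi|\cdot|^{-i\tau}$ where the square of the conductor of $\chi$ divides $N$. Regularity will be used only through the next proposition.

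\begin{proposition}\label{prop:regular}
Let $f$ be $\rho$-regular. Then
\begin{equation}\label{eq:subconvex}
L(1/2,\Ad f\times\sigma)\ll C(\sigma)^2\,t^{1-10^{-9}\rho}\qquad(\sigma\in\Sigma_N).
\end{equation}
Moreover, for fixed $c>0$ and $t^{c\rho}\leq M\leq t$,
\begin{equation}\label{eq:amplifier}
\sum_{M\leq p\leq2M}|\lambda_f(p)|\gg\frac M{(\log t)^2}.
\end{equation}
\end{proposition}

\begin{proof}
The values at $3/2$ in (ii) are bounded, by Kim--Sarnak. If $C(\sigma)\leq t^\rho$, apply (ii) with $\rho'=\rho$. Otherwise apply it with $\rho'=0$ and use $1\leq C(\sigma)t^{-\rho}$. For Eisenstein $\sigma$ we do this for each of the two factors. This proves \eqref{eq:subconvex}.

Write $-\frac{L'}L(s,\Ad f)=\sum\Lambda(n)a_nn^{-s}$, so that $a_p=\lambda_f(p)^2-1$ and $|a_n|\leq3n^{7/32}$. Fix a smooth $w\geq0$ supported in $[1,2]$, with integral $1$ and Mellin transform $\tilde w$. There are $O(\log(t+|y|))$ nontrivial zeros $s_0$ with $|\Im s_0-y|\leq1$. The explicit formula and regularity give
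\[
\sum_n\Lambda(n)a_nw(n/M)=-\sum_{s_0}\tilde w(s_0)M^{s_0}+O(\log t)\ll M(M^{-\rho}+t^{-\rho})\log t=o(M).
\]
Higher prime powers contribute $O(M^{3/4})$. The prime number theorem now gives $\sum\lambda_f(p)^2\log p\gg M$, the sum being over $M\leq p\leq2M$. The last part of (ii), with $\omega=1/\log t$, gives $\sum\lambda_f(p)^4\log p\ll M\log t$. By H\"older's inequality, $\sum|\lambda_f(p)|\log p\gg M(\log t)^{-1/2}$, which implies \eqref{eq:amplifier}.
\end{proof}

\subsection{Exponential sums}
We use Vinogradov's estimate in the following form \cite[Theorem 8.25]{IK}. Let $\varphi$ be real and smooth on $[M,2M]$, let $F\geq M\geq2$ and $C\geq1$, and suppose that $C^{-j^3}F\leq x^j|\varphi^{(j)}(x)|/j!\leq C^{j^3}F$ for all $x$ and all $j\geq1$. Then the sum of $e^{2\pi i\varphi(x)}$ over the integers in any subinterval is $O_C(M\exp(-c(\log M)^3/(\log F)^2))$, with $c>0$ absolute.

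\begin{lemma}\label{lem:weyl}
Let $2\leq M\leq t$, $w>0$ and $0<|\xi|\leq t^3$. Let $I$ be an interval on which $x-w$ and $x+w$ are positive and $\asymp M$. Put $F=|\xi|w/M$. Then, with $c_*>0$ absolute,
\[
\frac1M\sum_{x\in I\cap\Z}\Big(\frac{x+w}{x-w}\Big)^{i\xi/2}\ll F^{-1/2}+M^{-1/2}+\exp\Big(-2c_*\frac{(\log M)^3}{(\log t)^2}\Big).
\]
\end{lemma}

\begin{proof}
Let $\varphi(x)=\frac\xi{4\pi}\log\frac{x+w}{x-w}$. By the mean value theorem, $|\varphi^{(j)}(x)|/j!=\frac{|\xi|w}{2\pi}x_j^{-j-1}$ for some $x_j\in[x-w,x+w]$. Cover $I$ by $O(1)$ dyadic intervals, starting at its left endpoint. If $F\ll M$, the second derivative test bounds the sum by $O(F^{1/2}+MF^{-1/2})$. Otherwise Vinogradov's estimate applies, and $F\ll t^3$.
\end{proof}

\section{Proof of Theorem A}

\noindent By Lemma \ref{lem:density}, Theorem A follows from Theorem B on taking $\rho$ to be a small absolute multiple of $\eta$ and halving $\varepsilon$. From now on $f$ is $\rho$-regular, and we prove Theorem B.

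\subsection{Restriction norm formula}
Let $\mathcal{R}=\frac{2\pi}{|\ell|}\Z$ and write
\[
f(g_0a(s)i)=\sum_{r\in\mathcal{R}}b_re^{irs},\qquad\text{so that}\qquad\|f|_\ell\|_2^2=|\ell|\sum_{r\in\mathcal{R}}|b_r|^2.
\]
As $f$ is real, $|b_{-r}|=|b_r|$. Only the part of $f$ which is even about the geodesic matters. Accordingly, we define
\begin{equation}\label{eq:Phi}
\Phi_v(g)\coloneqq\tfrac12\big(\phi_v(g_0g)+\epsilon_f\phi_v(mRg_0g)\big)=\tfrac12\big(\phi_v(g_0g)+\epsilon_f\phi_v(mg_0m\,g)\big),
\end{equation}
and we abbreviate $\Phi_\alpha=\Phi_{v_\alpha}$. Since $f(-\bar z)=\epsilon_ff(z)$, we have
\begin{equation}\label{eq:even}
\Phi_{v_0}(g)=\tfrac12\big(f(z)+f(R\bar z)\big),\qquad z=g_0gi.
\end{equation}
The functional $\mathcal{L}(v)=\Phi_v(1)$ is continuous on smooth vectors and invariant under $a(|\ell|)$. So $\alpha\mapsto\Phi_\alpha(1)$ is a periodic distribution, and
\begin{equation}\label{eq:dr}
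\Phi_\alpha(1)=\sum_{r\in\mathcal{R}}d_r\hat\alpha(r)
\end{equation}
for some coefficients $d_r$ of polynomial growth.

\begin{lemma}\label{lem:bd}
We have $b_r=2\beta(r)d_r$, where
\[
\beta(r)\coloneqq\int_0^\infty v_0(x)x^{-1/2+i(t+r)}dx=\frac{\Gamma\big(\frac14+\frac{i(t+r)}2\big)\Gamma\big(\frac14+\frac{i(t-r)}2\big)}{2\sqrt\pi\,\Gamma(\frac12+it)}.
\]
\end{lemma}

\begin{proof}
The involution $v(x)\mapsto v(-x)$ sends $\pi_t(g)v_0$ to $\pi_t(mgm)v_0$. By \eqref{eq:even}, $\mathcal{L}$ takes the same value on these two vectors. Such vectors span a dense subspace of the smooth vectors, so $\mathcal{L}$ is invariant under the involution. Together with \eqref{eq:dr}, this shows that the functional
\[
v\longmapsto\frac1{|\ell|}\int_0^{|\ell|}\mathcal{L}(\pi_t(a(s))v)e^{-irs}ds-d_r\int_\R v(x)|x|^{-1/2+i(t+r)}dx
\]
is supported on $\{0,\infty\}$. It transforms under $a(s)$ by $e^{irs}$. But the eigenvalues of $a(s)$ on distributions with this support have modulus $e^{\pm(j+1/2)s}$ with $j\in\Z_{\geq0}$. Hence the functional vanishes. Evaluate it at $v_0$; the integral defining $\beta$ is a beta integral.
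\end{proof}

\subsection{The gamma factors and the highest frequencies}
By Plancherel and Stirling,
\begin{equation}\label{eq:beta}
\int_\R|\beta(r)|^2dr=\pi,\qquad|\beta(r)|^2\ll\frac{e^{-\pi\max(0,|r|-t)}}{(1+|t+r|)^{1/2}(1+|t-r|)^{1/2}}.
\end{equation}
For $T\geq2$ and $|r|\leq t-T/2$, Stirling's formula also gives
\begin{equation}\label{eq:betader}
(\log|\beta|)^{(j)}(r)\ll_jT^{-j},\qquad(\log\beta)^{(j+1)}(r)\ll_jT^{-j}\qquad(j\geq1).
\end{equation}

\begin{proposition}\label{prop:edge}
There is $c_0\in(0,1/2]$ such that $\sum_{|r|\geq t-t^{c_0}}|b_r|^2\ll t^{-c_0}$.
\end{proposition}

\begin{proof}
Let $K=\Q[R]$ and let $\mathbf{T}\subseteq\PGL_2$ be the corresponding torus. The compact group
\[
\mathbf{T}(\Q)\backslash\mathbf{T}(\A)/\big(\mathbf{T}(\A_{\mathrm{fin}})\cap\PGL_2(\hat\Z)\big)
\]
has finitely many components, and its identity component is $\R/|\ell|\Z$. Thus $b_r$ is a sum of $O(1)$ toric periods of the right $g_0$-translate of $\phi_{v_0}$, one for each character $\chi$ extending $e^{irs}$.

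By Waldspurger's formula \cite{Wal}, the squared modulus of such a period is a constant times $L(1/2,f_K\otimes\chi)/L(1,\Ad f)$, times local integrals of matrix coefficients over $\mathbf{T}$ at a fixed finite set of places. Here $f_K$ is the base change of $f$. The local integrals and Euler factors at the finite places in this set are bounded, by Kim--Sarnak. The archimedean integral is bounded by a constant times
\[
\int_\R\langle\pi_t(a(s))v_0,v_0\rangle e^{-irs}ds=2|\beta(r)|^2.
\]
We have $C(f_K\otimes\chi)\ll(1+|t+r|)^2(1+|t-r|)^2$. Result (iii) of Section \ref{sec:L} and \eqref{eq:beta} now give $|b_r|^2\ll t^{-2c_0}e^{-\pi\max(0,|r|-t)}$ for a small absolute $c_0$. Sum over $r$.
\end{proof}

\subsection{Equidistribution on the group}
Put $\mathfrak{m}\coloneqq\frac3{2\pi}(1+\kappa_f(N))$. It is well known that subconvexity implies effective quantum unique ergodicity; see \cite{BHMWW} and, for a uniform treatment of the local integrals, \cite{Nel}. We prove the version that we need.

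\begin{proposition}\label{prop:que}
There are $A,c_1>0$ such that, for all smooth vectors $v,w$ and all smooth $\Psi$ supported in $\mathcal{U}_1$,
\[
\int_G\Psi\,\Phi_v\overline{\Phi_w}\,dg=\mathfrak{m}\langle v,w\rangle\int_G\Psi\,dg+O\big(t^{-c_1\rho}\|v\|\|w\|\|\Psi\|_{C^A}\big).
\]
\end{proposition}

\begin{proof}
By density we may take $v,w$ to be $\mathrm{SO}(2)$-finite unit vectors. Write $mR=\gamma_1\diag(N,1)\gamma_2$ with $\gamma_1,\gamma_2\in\SL_2(\Z)$, and put $\phi_v^N(g)=\phi_v(\diag(N,1)g)$. Then
\[
\Phi_v(g)=\tfrac12(\phi_v+\epsilon_f\phi_v^N)(\gamma_2g_0g),
\]
and $\phi_v,\phi_v^N$ are functions on $\Gamma_0(N)\backslash G$. Averaging $\phi_v^N$ over $\Gamma_0(N)\backslash\Gamma$ amounts to averaging $\phi_v$ over the classes of primitive matrices of determinant $N$. By \eqref{eq:kappa} the result is $\epsilon_f\kappa_f(N)\phi_v$. Hence $\frac14(\phi_v+\epsilon_f\phi_v^N)\overline{(\phi_w+\epsilon_f\phi_w^N)}$ has mean value $\mathfrak{m}\langle v,w\rangle$.

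Translate $\Psi$ by $\gamma_2g_0$, sum over $\Gamma_0(N)$, and expand the resulting function $\tilde\Psi$ spectrally. The constant function gives the main term. For each $\sigma\in\Sigma_N$ choose an orthonormal basis of the level $N$ vectors consisting of pure tensors $\varphi$, each of a single weight. Let $\phi_1\in\{\phi_v,\phi_v^N\}$ and $\phi_2\in\{\phi_w,\phi_w^N\}$; these are also pure tensors. The triple product formula gives
\[
|\langle\phi_1\overline{\phi_2},\varphi\rangle|^2\ll\frac{|L(1/2,\sigma)L(1/2,\Ad f\times\sigma)|}{L(1,\Ad f)^2L^*(1,\Ad\sigma)}\,I_\infty\prod_{p\mid N}I_p,
\]
where $I_p$ is the integral over $\PGL_2(\Q_p)$ of the absolute value of the product of the three normalized local matrix coefficients, and similarly for $I_\infty$.

For cuspidal $\sigma$ this is Ichino's formula \cite{Ich}, with $L^*=L$. For Eisenstein $\sigma$ we have $L^*(1,\Ad\sigma)=|L(1+2i\tau,\chi^2)|^2$, and the formula comes from unfolding and \cite[Lemma 3.4.2 and Section 4.4]{MV}. The local identity there extends analytically throughout the range of absolute convergence. In both cases $L^*(1,\Ad\sigma)\gg C(\sigma)^{-1}$, by \cite{HL} and classical bounds.

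Let $\Xi$ be the Harish-Chandra function. By Kim--Sarnak, matrix coefficients of unit vectors of bounded level, or of a single weight, are $O(\Xi^{3/4})$; see \cite[Section 2.5]{MV}. As $\Xi^{9/4}$ is integrable, $I_p\ll1$. At infinity the matrix coefficient of $\varphi$ is $O(\|g\|^{-1/2})$. On each of the two components of $\PGL_2(\R)$ we decompose dyadically in $\|g\|$, and apply Cauchy--Schwarz and Lemma \ref{lem:schur} to the other two coefficients. This gives
\[
I_\infty\ll\sum_{j\geq1}2^{-j/2}\,\frac jt\ll\frac1t.
\]
By \eqref{eq:subconvex} and convexity for $L(1/2,\sigma)$, we obtain $\langle\phi_1\overline{\phi_2},\varphi\rangle\ll C(\sigma)^2t^{-c_1\rho}$. Finally, integration by parts, Bessel's inequality and Weyl's law show that the spectral sum and integral of $C(\sigma)^2|\langle\tilde\Psi,\varphi\rangle|$ is $O(\|\Psi\|_{C^A})$ for an absolute $A$.
\end{proof}

\subsection{Test vectors}
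The map $\alpha_1(u)\overline{\alpha_2(u')}\mapsto\Phi_{\alpha_1}\overline{\Phi_{\alpha_2}}$ extends to a continuous linear map
\[
C_c^\infty(\R^2)\to C^\infty(G),\qquad k\mapsto[k].
\]
It commutes with the Lie algebra, which acts on $k(u,u')$ by the sum of \eqref{eq:lie} in $u$ and its complex conjugate in $u'$.

Let $0<\delta\leq1$, $T\geq t\delta^2$ and $u_0=\log(1/\delta)$. We consider the kernels
\begin{equation}\label{eq:kernel}
k_{q,h}(u,u')\coloneqq q(u-u_0,u'-u_0)\int_\R h\Big(\frac{\xi-t}T\Big)e^{-i\xi(u-u')}d\xi,
\end{equation}
where $q$ and $h$ are smooth and supported in $[-|\ell|-1,|\ell|+1]^2$ and $[-3,3]$ respectively. Put
\[
\mathcal{N}\coloneqq\|q\|_{C^9}\|h\|_{C^4},\qquad\mathcal{M}(\delta)\coloneqq\sup_{\mathcal{S}(v)\leq1}\int_{\mathcal{U}_\delta}|\Phi_v(g)|^2dg.
\]

\begin{lemma}\label{lem:kernel}
Let $k=k_{q,h}$.
\begin{enumerate}[(i)]
\item If $\delta=1$, then $[k](1)\ll T\mathcal{N}$.
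\item If $T=t\delta^2\geq1$, then $[k](1)\ll t\mathcal{M}(\delta)\mathcal{N}$.
\item If $\delta=1$ and $T=t$, then $[k](1)=\mathfrak{m}\int k(u,u)\,du+O(t^{1-c_2\rho}\mathcal{N})$ for some $c_2\in(0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that each of $Y_0,\delta Y_1,\delta Y_2$ maps $k_{q,h}$ to a sum of at most two kernels $k_{q_1,h_1}$ with $\|q_1\|_{C^j}\ll_j\|q\|_{C^{j+1}}$ and $\|h_1\|_{C^j}\ll_j\|h\|_{C^{j+1}}$.

For $Y_0=-\partial_u-\partial_{u'}$ this is clear. For the other two, note that $\delta e^{-u}=\delta^2e^{-(u-u_0)}$ and $\delta e^u=e^{u-u_0}$. So the terms from \eqref{eq:lie} in which $q$ is differentiated or multiplied by $1/2$ have the required form. The remaining term multiplies the integrand of \eqref{eq:kernel} by
\[
i\delta^2(t+\xi)\big(e^{-(u-u_0)}-e^{-(u'-u_0)}\big)\qquad\text{or}\qquad i(t-\xi)\big(e^{u-u_0}-e^{u'-u_0}\big).
\]
Each difference of exponentials is $u-u'$ times a fixed smooth function of $(u-u_0,u'-u_0)$, which we absorb into $q$. We remove the factor $u-u'$ by integrating by parts in $\xi$. Up to sign, this replaces $h(y)$ by the derivative of $(2t\delta^2/T+\delta^2y)h(y)$ or of $yh(y)$. This proves the claim.

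Next, fix $\vartheta_0\in C_c^\infty(\R)$ equal to $1$ on $[-|\ell|-1,|\ell|+1]$, and put $\alpha_\xi(u)=\vartheta_0(u-u_0)e^{-i\xi(u-u_0)}$. Fourier inversion in $q$ gives
\begin{equation}\label{eq:rankone}
[k]=\iiint h\Big(\frac{\xi-t}T\Big)q^*(\zeta,\zeta')\,\Phi_{\alpha_{\xi+\zeta}}\overline{\Phi_{\alpha_{\xi+\zeta'}}}\,d\xi\,d\zeta\,d\zeta',
\end{equation}
where $q^*(\zeta,\zeta')\ll\|q\|_{C^5}(1+|\zeta|+|\zeta'|)^{-5}$.

We always have $\int_{\mathcal{U}_1}|\Phi_\alpha|^2\ll\|\alpha\|_2^2$. In case (i), Cauchy--Schwarz therefore gives $\int_{\mathcal{U}_1}|[k]|\ll T\|q\|_{C^5}\|h\|_\infty$. In case (ii), \eqref{eq:lie} shows that $\mathcal{S}(v_{\alpha_{\xi+\zeta}})\ll1+|\zeta|$ for $|\xi-t|\leq3T$, so $\int_{\mathcal{U}_\delta}|[k]|\ll T\mathcal{M}(\delta)\|q\|_{C^5}\|h\|_\infty$. By the claim, we may apply these bounds to the derivatives of $[k]$ as well. Then \eqref{eq:sobolev} proves (i) and (ii).

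In case (iii), the same argument gives $Y_j[k]\ll t\mathcal{N}$ on $\mathcal{U}_1$. Let $\Psi\geq0$ be a bump function of integral $1$, supported within a small distance $\omega$ of the identity, with $\|\Psi\|_{C^A}\ll\omega^{-A-3}$. By \eqref{eq:rankone} and Proposition \ref{prop:que},
\[
[k](1)=\int_G\Psi[k]\,dg+O(\omega t\mathcal{N})=\mathfrak{m}\int k(u,u)\,du+O\big(t\mathcal{N}(\omega+t^{-c_1\rho}\omega^{-A-3})\big).
\]
Take $\omega=t^{-c_1\rho/(A+4)}$.
\end{proof}

\noindent Fix a smooth $\vartheta\geq0$ supported in $[-1,1]$ with $\int|\hat\vartheta|^2=1$. For $\nu\in\mathcal{R}$ put
\[
q_\nu(u,u')\coloneqq\frac{e^{-i\nu u'}}{|\ell|}\int_0^{|\ell|}\vartheta(u-s)\vartheta(u'-s)\,ds.
\]
Let $k=k_{q_\nu,h}$ and $V(\xi)=h((\xi-t)/T)$. Inserting \eqref{eq:dr} and integrating over $s$, we find
\begin{equation}\label{eq:fourier}
[k](1)=e^{i\nu u_0}\sum_{r\in\mathcal{R}}d_r\overline{d_{r-\nu}}\,(V*|\hat\vartheta|^2)(r),\qquad\int k(u,u)\,du=\frac{\mathbf{1}_{\nu=0}}{2\pi}\int V(\xi)\,d\xi.
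\end{equation}
Take $\nu=0$ and a fixed $h\geq0$ equal to $1$ on $[-2,2]$. Parts (i) and (ii) of Lemma \ref{lem:kernel} then give
\begin{align}
\sum_{|r|\leq T}|d_r|^2&\ll T&&(T\geq t),\label{eq:apriori}\\
\sum_{|r-t|\leq t\delta^2}|d_r|^2&\ll t\mathcal{M}(\delta)&&(t^{-1/2}\leq\delta\leq1).\label{eq:glancing}
\end{align}

\subsection{The main term}
Put $B\coloneqq t^{c_2\rho/20}$. Choose a smooth function $U\colon\R\to[0,1]$ which equals $1$ for $|\xi|\leq t-t/B$, vanishes for $|\xi|\geq t-t/(2B)$, and satisfies $U^{(j)}\ll_j(B/t)^j$. Define
\[
f_1(s)\coloneqq\sum_{r\in\mathcal{R}}U(r)b_re^{irs}.
\]

\begin{proposition}\label{prop:main}
For $\psi\in C^1(\ell)$ we have $\int_\ell\psi|f_1|^2ds=2\mathfrak{m}\int_\ell\psi\,ds+O(B^{-1/2}\|\psi\|_{C^1})$.
\end{proposition}

\begin{proof}
Let $\nu\in\mathcal{R}$ with $|\nu|\leq B$. By Lemma \ref{lem:bd},
\[
\frac1{|\ell|}\int_\ell|f_1|^2e^{-i\nu s}ds=\sum_rd_r\overline{d_{r-\nu}}\,V(r),\qquad V(\xi)\coloneqq4U(\xi)U(\xi-\nu)\beta(\xi)\overline{\beta(\xi-\nu)}.
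\]
From \eqref{eq:beta} and \eqref{eq:betader} we get $V^{(j)}\ll_jB^{2j+1/2}t^{-j-1}$. Hence $V-V*|\hat\vartheta|^2$ is $O(B^3t^{-2})$ for $|r|\leq2t$, and $O(Br^{-4})$ for $|r|>2t$. By \eqref{eq:apriori}, we may replace $V$ by $V*|\hat\vartheta|^2$ at a cost of $O(B^3/t)$.

Now apply \eqref{eq:fourier} and Lemma \ref{lem:kernel}(iii) with $h(y)=V(t+ty)$. Here $\mathcal{N}\ll B^{18}/t$, so
\[
\frac1{|\ell|}\int_\ell|f_1|^2e^{-i\nu s}ds=\mathbf{1}_{\nu=0}\,\frac{2\mathfrak{m}}\pi\int U^2|\beta|^2\,d\xi+O(B^{-2}).
\]
The integral on the right is $\pi+O(B^{-1/2})$ by \eqref{eq:beta}. In particular $\|f_1\|_2\ll1$. To conclude, replace $\psi$ by its Fej\'er mean with frequencies $|\nu|\leq B$. This has $O(B)$ terms and differs from $\psi$ by $O(B^{-1/2}\|\psi\|_{C^1})$ uniformly.
\end{proof}

\subsection{Oscillation in the Hecke returns}
It remains to bound $\mathcal{M}(\delta)$. The saving comes from the following proposition.

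\begin{proposition}\label{prop:returns}
Fix $C\geq1$. Let $P$ be large, and suppose that
\begin{equation}\label{eq:P}
P^{10}\leq M,\qquad M^2P^{60}\leq t,\qquad\log P\leq c_*\frac{(\log M)^3}{(\log t)^2}.
\end{equation}
Let $\vv$ be a smooth vector in a unitary representation of $G$ with
\begin{equation}\label{eq:vector}
\|\vv\|\leq1,\qquad\|Y_j\vv\|\ll t^2\quad(j=0,1,2),\qquad\int_G|\langle g\vv,\vv\rangle|^2dg\ll\frac1t.
\end{equation}
Let $Z\neq0$ be an integral matrix with $\tr Z=\tr(ZR)=0$ and operator norm at most $P$. Then
\[
\sum_{\substack{x,y\in\Z\\M/C\leq x\pm y\sqrt N\leq CM}}\big|\langle(x+yR+Z)\vv,\vv\rangle\big|\ll_C\frac{M^2}P.
\]
\end{proposition}

\begin{proof}
The matrix $Z$ anticommutes with $R$, and $z\coloneqq Z^2=-\det Z$ is an integer with $|z|\leq P^2$. Moreover $z\neq0$. Otherwise the kernel of $Z$ would be a rational line preserved by $R$, whose eigenvalues $\pm\sqrt N$ are irrational. All matrices in the sum have determinant $x^2-Ny^2-z>0$.

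The terms with $|y|\leq M/P$ contribute $O(M^2/P)$. From now on $M/P<|y|\ll M$. By Cauchy--Schwarz it is enough to prove
\begin{equation}\label{eq:goal}
\sum_y\sum_x\big|\langle(x+yR+Z)\vv,\vv\rangle\big|^2\ll M^2/P^2.
\end{equation}

\medskip\noindent\emph{The sum over $x$.} Put $w_y=(Ny^2+z)^{1/2}=|y|\sqrt N+O(1)$ and $H_y=(yR+Z)/w_y$. Then $H_y$ is traceless and bounded, and $H_y^2=1$. For fixed $y$, the integer $x$ runs over an interval on which $x\pm w_y\asymp M$. In $G$ we have
\[
x+yR+Z=\exp\Big(\frac12\log\Big(\frac{x+w_y}{x-w_y}\Big)H_y\Big).
\]
Let $\VV=\vv\otimes\bar\vv$, so that $\langle g\VV,\VV\rangle=|\langle g\vv,\vv\rangle|^2$. Let $\varpi_y$ be the spectral measure defined by $\langle e^{sH_y}\VV,\VV\rangle=\int e^{is\xi}d\varpi_y(\xi)$. It is positive, of mass at most $1$, and
\[
\sum_x\big|\langle(x+yR+Z)\vv,\vv\rangle\big|^2=\int_\R\sum_x\Big(\frac{x+w_y}{x-w_y}\Big)^{i\xi/2}d\varpi_y(\xi).
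\]
Since $\int\xi^2d\varpi_y=\|H_y\VV\|^2\ll t^4$, the range $|\xi|>t^3$ has mass $O(t^{-2})$. For $P^5\leq|\xi|\leq t^3$, Lemma \ref{lem:weyl} applies with $F\gg P^4$, and by \eqref{eq:P} the inner sum is $O(M/P^2)$.

For the remaining range we introduce the operator
\[
S_y\coloneqq\Big(\frac{P^5}2\int_{-P^{-5}}^{P^{-5}}e^{sH_y}ds\Big)^2
\]
on the tensor product. Its spectral multiplier is $(\sin(\xi/P^5)/(\xi/P^5))^2$. Thus $0\leq S_y\leq1$ and $\varpi_y([-P^5,P^5])\ll\langle S_y\VV,\VV\rangle$. We conclude that
\begin{equation}\label{eq:xsum}
\sum_x\big|\langle(x+yR+Z)\vv,\vv\rangle\big|^2\ll M/P^2+M\langle S_y\VV,\VV\rangle.
\end{equation}

\medskip\noindent\emph{The sum over $y$.} By Cauchy--Schwarz,
\begin{equation}\label{eq:ysum}
\Big(\sum_y\langle S_y\VV,\VV\rangle\Big)^2\leq\sum_{y,y'}|\langle S_y\VV,S_{y'}\VV\rangle|.
\end{equation}
The pairs with $|y-y'|\leq M/P^4$ contribute $O(M^2/P^4)$. For any other pair we use $\frac12\tr(H_yH_{y'})=(Nyy'+z)/(w_yw_{y'})$ and $|z|\geq1$ to obtain
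\[
\Delta\coloneqq\big|1-\tfrac14\tr(H_yH_{y'})^2\big|=\frac{N|z|(y-y')^2}{w_y^2w_{y'}^2}\gg\frac1{M^2P^8}.
\]
So $t\Delta\gg P^{52}$. The operator $S_y$ is the average of $e^{sH_y}$ against a probability density on $[-1,1]$ of size $O(P^5)$. Cauchy--Schwarz for the nonnegative operator $S_{y'}$, followed by Lemma \ref{lem:tori}, gives
\[
|\langle S_y\VV,S_{y'}\VV\rangle|^2\leq\langle S_yS_{y'}S_y\VV,\VV\rangle\ll P^{15}(t\Delta)^{-1/2}\ll P^{-11}.
\]
Hence \eqref{eq:ysum} is $O(M^2/P^4)$, that is, $\sum_y\langle S_y\VV,\VV\rangle\ll M/P^2$. Summing \eqref{eq:xsum} over $y$ proves \eqref{eq:goal}.
\end{proof}

\subsection{Amplification}

\begin{proposition}\label{prop:tube}
There is $c_3>0$ such that $\mathcal{M}(\delta)\ll\delta\,t^{-c_3\rho^3}$ whenever $t^{c_0}\leq t\delta^2\leq t/B$.
\end{proposition}

\begin{proof}
Let $\mathcal{S}(v)\leq1$. It is enough to bound $\int_{\mathcal{U}_\delta}|\phi_v(g_0g)|^2dg$, because the second term in \eqref{eq:Phi} is the same expression for the mirror image of $\ell$. Put
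\[
P=t^{4c_3\rho^3},\qquad M=P^{1/2}/\delta.
\]
Then $M\geq t^{c_2\rho/40}$ and $t/M^2\geq t^{c_0}/P$. So \eqref{eq:P} holds if $c_3$ is small enough in terms of $c_0,c_2,c_*$, and \eqref{eq:amplifier} applies.

Let $W\colon G\to[0,1]$ be given, in the coordinates of \eqref{eq:tube}, by a fixed smooth function equal to $1$ on $[-1,1]^3$ and supported in $[-2,2]^3$. Define $F\in C_c^\infty(G)$ and $\mu\geq0$ by
\[
F(g_0g)=W(g)\phi_v(g_0g),\qquad\mu=\int_GW(g)|\phi_v(g_0g)|^2dg.
\]
Then $\|F\|_2^2\leq\mu$. We will show that $\mu\ll(\log t)^4/M$, which suffices. Since $\delta^2\leq1/M$, we may assume $\mu\geq\delta^2$.

\medskip\noindent\emph{The amplified inequality.} Let $E(g)=\sum_{\gamma\in\Gamma}F(\gamma g)$, so that $\langle E,\phi_v\rangle=\mu$ and $\|E\|_2^2\ll\mu$. Let $\mathsf{T}_n$ be the Hecke operator with eigenvalue $\lambda_f(n)$ on $\phi_v$, and put
\[
\mathcal{A}=\sum_{M\leq p\leq2M}\sgn(\lambda_f(p))\,\mathsf{T}_p.
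\]
Then $\mu\sum|\lambda_f(p)|=\langle\mathcal{A}E,\phi_v\rangle\leq\|\mathcal{A}E\|_2$. We square this, use $\mathsf{T}_p\mathsf{T}_{p'}=\mathsf{T}_{pp'}+\mathbf{1}_{p=p'}$, and unfold. With $G$ acting on $L^2(G)$ by left translation, \eqref{eq:amplifier} gives
\begin{equation}\label{eq:amplified}
\frac{\mu^2M^2}{(\log t)^4}\ll M\mu+\frac1M\sum_{\substack{\gamma\in M_2(\Z)\\M^2\leq\det\gamma\leq4M^2}}|\langle\gamma F,F\rangle|.
\end{equation}

\medskip\noindent\emph{Spectral localization.} Let $F_1$ be the part of $F$, in the Plancherel decomposition of $L^2(G)$, carried by the $\pi_\tau$ with $|\tau^2-t^2|\leq t^2/2$. Put $F_2=F-F_1$. Let $\Omega$ be the Casimir operator, normalized to act on $\pi_\tau$ by $1/4+\tau^2$; it is nonpositive on the discrete series. Derivatives of $W$ of order $j$ are $O(\delta^{-j})$, and $\Omega\phi_v=(1/4+t^2)\phi_v$. Since $\mathcal{S}(v)\leq1$, the product rule gives
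\[
\|F_2\|_2\leq2t^{-2}\big\|(\Omega-\tfrac14-t^2)F\big\|_2\ll t^{-2}(t\delta^{-1}+\delta^{-2})\ll(t\delta)^{-1}.
\]
Hence $\|F_2\|_2^2\ll\mu(t\delta^2)^{-2}\leq\mu/P$. The decomposition commutes with translations. So, with $\vv=\mu^{-1/2}F_1$,
\begin{equation}\label{eq:localized}
|\langle gF,F\rangle|\ll\mu\big(|\langle g\vv,\vv\rangle|+1/P\big)\qquad(g\in G).
\end{equation}

We check \eqref{eq:vector}. Clearly $\|\vv\|\leq1$. On the support of $F$, left derivatives are bounded combinations of right derivatives, so $\|Y_j\vv\|\ll t\mu^{-1/2}\leq t^2$. The function $g\mapsto\langle gF_1,F_1\rangle=\langle gF_1,F\rangle$ is the conjugate of $F*F_1^*$, where $F_1^*(g)=\overline{F_1(g^{-1})}$. By the Plancherel theorem and Lemma \ref{lem:schur},
\[
\int_G|\langle gF_1,F_1\rangle|^2dg\leq\|F_1\|_2^2\sup_{|\tau^2-t^2|\leq t^2/2}\|\pi_\tau(F)\|_{\mathrm{op}}^2\ll\frac{\mu^2}t.
\]

\medskip\noindent\emph{The returns.} Suppose that $\gamma$ contributes to \eqref{eq:amplified}. After changing its sign if necessary, the matrix $g_0^{-1}\gamma g_0$ has positive diagonal entries $\asymp M$ and off-diagonal entries $O(M\delta)=O(P^{1/2})$. Write
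\[
2N\gamma=x+yR+Z,\qquad x=N\tr\gamma,\quad y=\tr(\gamma R).
\]
Then $x$, $y$ and $Z$ are integral, and $\tr Z=\tr(ZR)=0$. Conjugation by $g_0$ makes $x+yR$ diagonal, with entries $x\pm y\sqrt N$, and makes $Z$ antidiagonal. Thus $x\pm y\sqrt N\asymp M$, while $Z$ is a point of norm $O(P^{1/2})$ in a fixed lattice of rank two. There are $O(P)$ such $Z$.

The terms with $Z=0$ contribute $O(M^2\mu)$ to the sum in \eqref{eq:amplified}. By \eqref{eq:localized} and Proposition \ref{prop:returns}, each $Z\neq0$ contributes $O(M^2\mu/P)$. The right side of \eqref{eq:amplified} is therefore $O(M\mu)$, and $\mu\ll(\log t)^4/M$.
\end{proof}

\subsection{End of the proof}
Let $t^{c_0}\leq T\leq t/B$ and $\delta=(T/t)^{1/2}$. Lemma \ref{lem:bd}, \eqref{eq:beta}, \eqref{eq:glancing} and Proposition \ref{prop:tube} give
\[
\sum_{T/2\leq t-r\leq T}|b_r|^2\ll(tT)^{-1/2}\,t\mathcal{M}(\delta)=\frac{\mathcal{M}(\delta)}\delta\ll t^{-c_3\rho^3}.
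\]
We sum over $O(\log t)$ dyadic values of $T$, use $|b_{-r}|=|b_r|$, and add Proposition \ref{prop:edge}. This yields
\[
\big\|f|_\ell-f_1\big\|_2^2\ll\sum_{|r|\geq t-t/B}|b_r|^2\ll t^{-c_3\rho^3}\log t+t^{-c_0}.
\]
Since $\|f_1\|_2\ll1$ and $2\mathfrak{m}=\frac3\pi(1+\kappa_f(N))$, Proposition \ref{prop:main} and Cauchy--Schwarz show that
\[
\int_\ell\psi|f|^2ds=\frac3\pi\big(1+\kappa_f(N)\big)\int_\ell\psi\,ds+O\big(\|\psi\|_{C^1}t^{-c\rho^3}\big)
\]
for an absolute $c>0$. This proves Theorem B, and with it Theorem A. \qed

\end{document}
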